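# Homotopy automorphisms of the operad of stable curves of genus zero

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

B. Fresse [F] and G. Horel [Ho] showed that the Grothendieck–Teichmüller group, in its rational and profinite versions, is the group of homotopy automorphisms of the completed little disks operad. P. Boavida de Brito, G. Horel and M. Robertson [BHR] extended the profinite statement to framed disks. Using a theorem of G. Drummond-Cole [DC], they obtained an action on the profinite completion of the Deligne–Mumford operad $\overline M=\{\overline M_{0,n+1}\}$, and proved that it is non-trivial. As far as we know, neither the kernel of this action nor the full group of automorphisms has been determined, for any completion. The difficulty is that the spaces $\overline M_{0,n+1}$ are simply connected, so the braid groups on which the Grothendieck–Teichmüller group is defined have disappeared.

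We solve both problems. *The space of homotopy automorphisms of the rationalization of $\overline M$ is the discrete group $GT(\mathbb Q)$. For the $p$-completion it is the pro-$p$ version $GT_p$, and for the profinite completion it is $\prod_pGT_p$.*

The method comes from D. Tamarkin's paper [T]. He detects a symmetry of an operad by restricting it along a map from a simpler operad. The resulting relative deformation complex depends only on a module over the commutative operad, and a large class of modules, the tensor products, is invisible to it. We restrict along the map from the little disks to $\overline M$ and find a second invisible class: modules spanned by operations that contain a freely adjoined unary operation. Since $\overline M$ is built from the framed disks by adjoining unary cells, the test does not distinguish these two operads. To pass from modules to spaces we use a cosimplicial argument in the style of A. Bousfield [B].

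## 2. Notations

The field $k$ is $\mathbb Q$ or $\mathbb F_p$. Accordingly, $Z_k$ is $\mathbb Q$ or $\mathbb Z_p$. Spaces are simplicial sets, and mapping spaces are derived.

Operads have one colour. An operad $P$ is *unitary* if $P(0)$ is a point. Maps, coproducts and pushouts of operads always refer to the parts of positive arity; the point $P(0)$ serves only to delete inputs. We write $\mathrm{Com}$ for the operad all of whose spaces are points.

## 3. Disks, stable curves and the Grothendieck–Teichmüller group

### 3.1. The operads

**3.1.1.** Let $E$ be the Fulton–MacPherson model of the little 2-disks operad. It is unitary, $E(1)$ is a point, and $G=SO(2)$ acts on it by rotations. The framed operad is $F=E\rtimes G$, with $F(n)=E(n)\times G^n$. We also regard $G$ as an operad concentrated in arity 1.

**3.1.2.** Let $\overline M(n)=\overline M_{0,n+1}(\mathbb C)$ for $n\ge2$, and let $\overline M(1)$ be a point. The composition glues stable curves. The theorem of [DC] states that $\overline M$ is the homotopy pushout of operads
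$$F\longleftarrow G\longrightarrow *, \tag{1}$$
where $*$ is the initial operad. Let $j$ be the composite $E\to F\to\overline M$.

### 3.2. Completions

For a space $X$, let $kX$ be the space of finite formal sums $\sum a_ix_i$ with $a_i\in k$ and $\sum a_i=1$. This is a symmetric monoidal monad. An operad $P$ therefore gives a cosimplicial operad $k^{\bullet+1}P$. Its homotopy limit is the Bousfield–Kan completion $k_\infty P$ [BK].

We write $P_k$ for the completion regarded as a pro-object, so that
$$\mathrm{Map}(P_k,Q_k)=\mathrm{Map}(P,k_\infty Q).$$
The spaces $\overline M(n)$ are simply connected. Hence $\mathrm{Map}(\overline M_k,\overline M_k)$ is also the space of self-maps of the ordinary rationalization or $p$-completion of $\overline M$.

### 3.3. The Grothendieck–Teichmüller group

Let $\mathrm{PaB}$ be the operad of parenthesized braids. It is an operad in groupoids, with classifying space equivalent to $E$. Let $\mathrm{PaB}_k$ be its Malcev or pro-$p$ completion.

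Denote by $\underline{GT}_k$ the monoid of continuous endomorphisms of $\mathrm{PaB}_k$ that fix the objects. Its invertible elements form Drinfeld's group $GT(\mathbb Q)$, respectively $GT_p$ [D, F].

The following is the computation of Fresse and Horel, in the form that we need.

**CLAIM 3.1.** *We have $\pi_0\mathrm{Map}(E_k,E_k)=\underline{GT}_k$. Evaluation at a binary operation is an equivalence from each component to $k_\infty E(2)\simeq K(Z_k,1)$.*

*Proof.* The completion of a finite wedge of circles is aspherical, and its fundamental group is the completed free group [BK, IV.5.3]. The Fadell–Neuwirth fibrations have trivial monodromy on homology. By the fibre lemma [BK, II.5.1], $k_\infty E$ is thus the classifying space of $\mathrm{PaB}_k$, and maps into it can be computed in operads in groupoids.

The objects of $\mathrm{PaB}$ form the free operad on one binary operation. So $\mathrm{PaB}$ is cofibrant, and every map $\mathrm{PaB}\to\mathrm{PaB}_k$ is isomorphic to one that fixes the objects.

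An isomorphism out of such a map is freely determined by its value on the binary generator, which is a power $c\in Z_k$ of the full twist. Its value on both parenthesizations of three letters is the $c$-th power of the central full twist. It therefore changes neither the image of the braiding nor that of the associator. These two morphisms generate $\mathrm{PaB}$, so the groupoid of maps is $\underline{GT}_k\times BZ_k$. ∎

## 4. Automorphisms of $\overline M$

### 4.1. The main theorem

**THEOREM 4.1.** *The space $\mathrm{Map}(\overline M_k,\overline M_k)$ is homotopy discrete. For each $g\in\underline{GT}_k$ there is an endomorphism $\bar g$ of $\overline M_k$, unique up to homotopy, with $\bar g\,j\simeq j\,g$. The map $g\mapsto\bar g$ is an isomorphism of monoids*
$$\underline{GT}_k\cong\pi_0\mathrm{Map}(\overline M_k,\overline M_k).$$
*In particular, $\mathrm{Aut}^h(\overline M_{\mathbb Q})\simeq GT(\mathbb Q)$ and $\mathrm{Aut}^h(\overline M_{\mathbb F_p})\simeq GT_p$.*

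**COROLLARY 4.2.** *The space of homotopy automorphisms of the profinite completion of $\overline M$ is $\prod_pGT_p$. The action of $\widehat{GT}$ from [BHR] is the natural map $\widehat{GT}\to\prod_pGT_p$. This action is not faithful.*

By the recently proved Deligne–Drinfeld conjecture [O, W], the Lie algebra of the prounipotent part of $\mathrm{Aut}^h(\overline M_{\mathbb Q})$ is therefore topologically free on one generator in each odd weight at least 3. We do not use this below.

### 4.2. A linear version

Let $k=\mathbb Q$. Let $\mathfrak t_w(n)$ be the part of weight $w$ of the Drinfeld–Kohno Lie algebra on $n$ strands. Let $\mathrm{Harr}^n$ denote Harrison cohomology in arity $n$ (see 5.1.2). It is shown in [T] that, for $w\ge2$, $\mathrm{Harr}^3(\mathfrak t_w)$ is the part $\mathfrak{grt}^w$ of weight $w$ of the Grothendieck–Teichmüller Lie algebra.

**THEOREM 4.3.** *For $w\geq2$ and all $n$,*
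$$\mathrm{Harr}^n\big(H_{2w}(\overline M)\big)\cong\mathrm{Harr}^{n-2w+1}(\mathfrak t_w).$$
*In particular, $\mathfrak{grt}^w$ is the Harrison cohomology at the middle homology group $H_{2w}(\overline M_{0,2w+3})$.*

## 5. Reduction of the main theorem

### 5.1. Homotopy-theoretical background

**5.1.1. Maps up to conjugation.** Let $Q$ be an operad with $Q(1)$ grouplike. Viewed as an $\infty$-operad, $Q$ has $BQ(1)$ as its space of colours. Let $\Psi(Q)$ be the space of maps of $\infty$-operads from the positive-arity part of $E$ to $Q$. There is a fibre sequence
$$\mathrm{Map}(E,Q)\to\Psi(Q)\to BQ(1). \tag{2}$$
Thus $\Psi(Q)$ is the homotopy quotient of $\mathrm{Map}(E,Q)$ by conjugation. We use two properties.

- (a) If $Q(1)$ is contractible, then $\Psi(Q)\simeq\mathrm{Map}(E,Q)$.
- (b) If $Q=\operatorname{holim}Q_i$ and the space $\operatorname{holim}BQ_i(1)$ is connected, then $\Psi(Q)\simeq\operatorname{holim}\Psi(Q_i)$.

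For (b), note that the limit of the $\infty$-operads $Q_i$ has $\operatorname{holim}BQ_i(1)$ as its space of colours. Its full suboperad on the base colour is $Q$.

**5.1.2. Modules.** A *module* is a contravariant functor $M$ from finite pointed sets to abelian groups that vanishes on the one-point set. These are the $\mathrm{comm}_1$-modules of [T] with zero nullary part; see also [P]. We write $M(X)$ for the value on $X\sqcup\{*\}$, and call the elements of $X$ letters. The structure maps are generated by permutations and by three operations: doubling a letter, adding a new letter, and deleting a letter.

Let $P$ be a unitary operad of connected spaces. Then $H_q(P;k)$ is a module for $q\ge1$. Doubling and adding are composition with a binary operation at an input and at the output. Deleting is insertion of $P(0)$. If the spaces $P(n)$ are simple, $\pi_q(P)$ is a module in the same way.

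For a pointed simplicial finite set $Y$, we denote by $M(Y)$ the resulting cosimplicial group, and also its cochain complex. Put $S^1=\Delta^1/\partial\Delta^1$ and $S^2=S^1\wedge S^1$. Over $\mathbb Q$, the Harrison complex is the subcomplex of $M(S^1)$ of elements vanishing on shuffles. It is a natural direct summand.

**5.1.3. Abelian operads.** A module is an operad in abelian groups with respect to the direct sum. To form $x\circ_iy$, replace the $i$-th letter of $x$ by the letters of $y$, adjoin the other letters of $x$ to $y$, and take the sum. By the Dold–Kan correspondence, a chain complex of modules $M$ in positive degrees thus gives an operad of Eilenberg–MacLane spaces $K(M)$.

**LEMMA 5.1.** *There is an exact functor $D$ from bounded complexes of modules to complexes of abelian groups such that $D(M)\simeq M(S^2)[2]$. For $M$ in positive degrees, there is a natural equivalence $\Psi(K(M))\simeq\Omega^\infty(D(M)[1])$.*

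Here $[1]$ raises homological degrees by one. The complex $D(M)$ is the relative deformation complex of $E\to\mathrm{Com}$ with coefficients in $M$. The lemma is a form of a theorem of Francis and Lurie, and we derive it in the Appendix.

### 5.2. Back to the Grothendieck–Teichmüller group

**CLAIM 5.2.** *The space $\Psi(k_\infty F)$ is homotopy discrete. The inclusion $E\to F$ identifies its set of components with $\underline{GT}_k$.*

*Proof.* Let $I$ be the module $I(X)=Z_k^X$. The operad $k_\infty(\mathrm{Com}\rtimes G)$ is $K(I[1])$. The complex $I(S^2)$ is the reduced cochain complex of $S^2$. By Lemma 5.1, $\Psi(K(I[1]))\simeq K(Z_k,2)$.

The map $\mathrm{Com}\to K(I[1])$ is fixed by conjugation. So the projection (2) from $\Psi(K(I[1]))$ to $Bk_\infty G\simeq K(Z_k,2)$ has a section. As $Z_k$ is an indecomposable abelian group, this projection is an equivalence. Hence $\mathrm{Map}(E,K(I[1]))$ is contractible.

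Since $k_\infty E$ is the homotopy fibre of $k_\infty F\to K(I[1])$, we get
$$\mathrm{Map}(E,k_\infty E)\simeq\mathrm{Map}(E,k_\infty F).$$
Conjugation by $G$ acts on $E\subset F$ by rotations. So $\Psi(k_\infty F)$ is the homotopy quotient of $\mathrm{Map}(E_k,E_k)$ by rotations of the target. The orbit map $G\to E(2)$ is an equivalence. By Claim 3.1, every component is therefore a homotopy torsor under $k_\infty G$, and the quotient is $\underline{GT}_k$. ∎

**CLAIM 5.3.** *For every operad $Q$, restriction along $j$ gives an equivalence*
$$\mathrm{Map}(\overline M,Q)\simeq\mathrm{Map}(E,Q)^{hG}.$$

*Proof.* By (1), the left side is the space of maps $F\to Q$ of operads under $G$, where $G\to Q(1)$ is trivial.

The functor $P\mapsto P\rtimes G$ of [SW] goes from operads with $G$-action to operads under $G$. Its right adjoint sends $Q$ to $Q$ with the conjugation action. This is a Quillen adjunction, and both functors preserve weak equivalences. So the left side is the space of homotopy equivariant maps $E\to Q$, with $G$ acting trivially on $Q$. ∎

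### 5.3. Recapitulation

Claim 5.3 replaces $\overline M$ by $E$ as the source of a map, and Claim 5.2 computes the maps from $E$ to the completed framed disks. It remains to change the target.

**PROPOSITION 5.4.** *The map $\Psi(k_\infty F)\to\Psi(k_\infty\overline M)$ is an equivalence.*

## 6. Free unary operations and the vanishing lemma

### 6.1. A resolution of $\overline M$

**6.1.1.** The bar construction of the diagram (1) is the simplicial operad
$$P_s=F\sqcup G\sqcup\dots\sqcup G\qquad(s\text{ copies of }G).$$
The first face maps the first copy of $G$ into $F$. The inner faces identify adjacent copies, and the last face kills the last copy.

In the absence of nullary operations, a coproduct of operads is built from products of their components, indexed by trees with labelled leaves. These trees have no automorphisms. So the $P_s$ are homotopy coproducts, and $|P_\bullet|\simeq\overline M$ under $P_0=F$.

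Each $P_s$ is unitary: an input of a tree of operations is deleted using $F(0)$, on which every copy of $G$ acts trivially. The faces and degeneracies respect this structure.

**6.1.2.** By the same description and the Künneth formula,
$$H_*(P_s;k)=BV\sqcup\Lambda[\Delta_1]\sqcup\dots\sqcup\Lambda[\Delta_s]. \tag{3}$$
Here $BV=H_*(F;k)$, and $\Delta_i$ is the unary operation of degree 1 coming from the $i$-th copy of $G$.

### 6.2. The vanishing lemma

**LEMMA 6.1.** *For all $q,s\ge1$, let $M=H_q(P_s;k)/H_q(P_0;k)$. Then the complexes $M(S^1)$ and $M(S^2)$ are acyclic.*

*Proof.* A monomial in (3) is a composite of elements of $BV$ and of operations $\Delta_1,\dots,\Delta_s$. Call a letter *black* if its path to the output passes through some $\Delta_i$, and *white* otherwise.

The relations of the coproduct are homogeneous, so (3) is graded by the set of black letters. The module $M$ is the sum of the components in which this set is non-empty. Doubling a letter gives two letters of the same colour. An added letter is white. Deleting a white letter does not change the colours of the others.

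*One circle.* An element of degree $n$ in $M(S^1)$ has its letters arranged in a word of length $n$. The differential is $d=\sum_{i=0}^{n+1}(-1)^id^i$. Here $d^0$ and $d^{n+1}$ add a letter at the two ends, and the other $d^i$ double the $i$-th letter. Let $\sigma_i$ delete the $i$-th letter.

Let $x$ be homogeneous, with exactly $m$ white letters before its first black letter. Put
$$hx=(-1)^{m-1}\sigma_mx\quad(m\ge1),\qquad hx=0\quad(m=0).$$
The element $d^ix$ begins with $m+1$ white letters if $i\le m$, and with $m$ white letters if $i>m$. We have $\sigma_{m+1}d^m=\mathrm{id}$. For $m\ge1$ we also have
$$\sigma_{m+1}d^i=d^i\sigma_m\quad(i<m),\qquad\sigma_md^i=d^{i-1}\sigma_m\quad(i>m).$$
If $m=0$, these formulas give $hdx=x$. If $m\ge1$, they give
$$hdx=x+(-1)^m\sum_{i=0}^{n}(-1)^id^i\sigma_mx=x-dhx.$$
So $M(S^1)$ is contractible.

*A wedge of $a\geq1$ circles.* By the Eilenberg–Zilber theorem we may give each circle its own simplicial direction. The letters then form $a$ words, with one differential for each word.

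The set of words containing a black letter is non-empty, and all the differentials preserve it. So the multicomplex is a direct sum indexed by these sets. On each summand, apply $h$ to the first word in the set. This homotopy commutes with the differentials of the other words, so the total complex is acyclic. For $a=0$ the complex is zero.

*The sphere.* In degree $a$ of its first direction, the bisimplicial set $S^1\wedge S^1$ is a wedge of $a$ circles. Thus $M(S^2)$ is computed by a first-quadrant double complex with acyclic columns. ∎

### 6.3. Passage to non-linear functors

**6.3.1.** For a positively graded $k$-vector space $V$, put
$$T(V)=\widetilde H_*\Big(\prod_qK(V_q,q);k\Big).$$
The functor $T(V)_q$ depends only on $V_1,\dots,V_q$. By the Künneth formula, its $m$-th cross effect is the part of degree $q$ of a tensor product of $m$ positively graded spaces. So it is polynomial of degree at most $q$.

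Let $X$ be connected. Then $kX$ is a torsor under a connected simplicial vector space with homotopy groups $\widetilde H_*(X;k)$. Translations of a connected simplicial group are homotopic to the identity. The homotopy class of a map of simplicial vector spaces is determined by its effect on homotopy groups. Hence $\widetilde H_*(kX;k)\cong T(\widetilde H_*(X;k))$, naturally in $X$. By iteration,
$$\pi_*(k^{r+1}X)\cong T^r\big(\widetilde H_*(X;k)\big). \tag{4}$$

**6.3.2.** Fix $r\ge0$ and $q\ge1$, and put $Y_s=k^{r+1}P_s$. This is a unitary operad of connected simple spaces. Let $N_\bullet$ be the normalized complex of the simplicial module $s\mapsto\pi_q(Y_s)$. In particular, $N_0=\pi_q(Y_0)$.

**CLAIM 6.2.** *The complex $N_\bullet$ is bounded, and $N_s(S^2)$ is acyclic for every $s\ge1$.*

*Proof.* A monomial of degree $i$ in (3) involves at most $i$ of the operations $\Delta_1,\dots,\Delta_s$. If it omits one of them, it is degenerate. So the normalized complex of $H_i(P_\bullet;k)$ vanishes above degree $i$, in all arities.

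A polynomial functor of degree $e$ takes a simplicial object whose normalized complex vanishes above degree $l$ to one whose normalized complex vanishes above degree $el$ [DP, §4]. Together with (4), this proves boundedness.

The degeneracy $P_0\to P_s$ has a retraction. By Lemma 6.1, the map
$$\widetilde H_*(P_0;k)(S^2)\to\widetilde H_*(P_s;k)(S^2)$$
is therefore a quasi-isomorphism of cosimplicial graded vector spaces. Over a field, it is then a cosimplicial homotopy equivalence. Any functor applied termwise preserves cosimplicial homotopies. Applying $T^r$ and using (4), we see that $\pi_q(Y_0)(S^2)\to\pi_q(Y_s)(S^2)$ is a quasi-isomorphism.

For $s\geq1$, the Dold–Kan decomposition makes $N_s$ a direct summand of the module $\pi_q(Y_s)/\pi_q(Y_0)$. The claim follows. ∎

**COROLLARY 6.3.** *The map $\Psi(K(N_0[q+1]))\to\Psi(K(N_\bullet[q+1]))$ is an equivalence.*

*Proof.* The quotient $N_\bullet/N_0$ is a finite extension of shifts of the modules $N_s$ with $s\ge1$. By Claim 6.2 and Lemma 5.1, $D(N_\bullet/N_0)$ is acyclic. ∎

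### 6.4. Postnikov towers

**CLAIM 6.4.** *For every $r\ge0$, the map $\Psi(k^{r+1}F)\to\Psi(k^{r+1}\overline M)$ is an equivalence.*

*Proof.* The functor $k$ commutes with the diagonal of a bisimplicial set. So the map in question is $\Psi(Y_0)\to\Psi(|Y_\bullet|)$.

The Postnikov tower of a connected simple space, together with its $k$-invariants, is a product-preserving functor of that space. It therefore gives homotopy pullbacks of operads, natural in $s$:
$$\tau_{\le q}Y_s\simeq\tau_{\le q-1}Y_s\times_{K(\pi_q(Y_s)[q+1])}\mathrm{Com}.$$
The base spaces are connected, so geometric realization preserves these pullbacks. Writing $W_q=|\tau_{\le q}Y_\bullet|$, we obtain
$$W_q\simeq W_{q-1}\times_{K(N_\bullet[q+1])}\mathrm{Com},\qquad W_0=\mathrm{Com}.$$

The spaces $BW_q(1)$ and the classifying spaces of the unary parts of the bases are simply connected. The same holds for the tower of $Y_0$. So 5.1.1(b) applies to all these pullbacks. By Corollary 6.3 and induction on $q$, the map $\Psi(\tau_{\le q}Y_0)\to\Psi(W_q)$ is an equivalence.

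The maps $Y_0\to\tau_{\le q}Y_0$ and $|Y_\bullet|\to W_q$ are $(q+1)$-connected in every arity. Thus the two towers have limits $Y_0$ and $|Y_\bullet|$, and 5.1.1(b) applies to these limits too. ∎

### 6.5. Proof of Proposition 5.4

We take the homotopy limit over $r$ in Claim 6.4. It suffices to check the condition of 5.1.1(b) on both sides.

For $\overline M$, all the spaces $Bk^{r+1}\overline M(1)$ are contractible.

For $F$, we must show that $\operatorname{holim}_rBk^{r+1}G$ is connected. The groups $\pi^r\pi_t(k^{\bullet+1}G)$ form the $E_2$-term of the unstable Adams spectral sequence of the circle [BK2]. They vanish unless $t-r=1$. Indeed, over $\mathbb Q$ the algebra $H^*(G)$ is free graded commutative. Over $\mathbb F_p$ it is the enveloping algebra of the unstable module $\widetilde H^*(G)$, whose minimal resolution has one generator, of degree $r+1$, in each homological degree $r$.

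After delooping, the cohomotopy groups are concentrated on the line $t-r=2$. So the homotopy limit is connected [BK, X.7]. ∎

### 6.6. Proof of the main theorem

The space $k_\infty\overline M(1)$ is contractible. By 5.1.1(a), Proposition 5.4 and Claim 5.2, the space $\mathrm{Map}(E_k,\overline M_k)$ is homotopy discrete, and composition with $j$ is a bijection
$$j_*:\underline{GT}_k\to\pi_0\mathrm{Map}(E_k,\overline M_k).$$

A connected group acting on a homotopy discrete space has the whole space as its homotopy fixed points. By Claim 5.3, the map
$$j^*:\mathrm{Map}(\overline M_k,\overline M_k)\to\mathrm{Map}(E_k,\overline M_k)$$
is therefore an equivalence.

Hence $\bar g=(j^*)^{-1}j_*g$ exists, is unique, and depends bijectively on $g$. Finally,
$$\bar g\,\bar h\,j\simeq\bar g\,j\,h\simeq j\,gh,$$
so $\overline{gh}\simeq\bar g\,\bar h$ by uniqueness. This proves Theorem 4.1. ∎

### 6.7. Proof of Corollary 4.2

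The profinite completion of a simply connected finite complex is the product of its $p$-completions. So the first assertion follows from Theorem 4.1.

The action of [BHR] is induced through (1) by an action on the completed framed disks, which extends the action on the completed disks. It thus commutes with $j$ up to homotopy. The uniqueness in Theorem 4.1 identifies it with the natural map.

The group $GT_p$ acts faithfully on the free pro-$p$ group of rank two. The kernel of $GT_p\to\mathbb Z_p^\times$ acts trivially on the abelianization, so it is a pro-$p$ group. Hence $\prod_pGT_p$ is prosolvable. On the other hand, $\widehat{GT}$ contains $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ by Belyi's theorem [D], and this group is not prosolvable. ∎

### 6.8. Proof of Theorem 4.3

Take $k=\mathbb Q$ and $r=0$, and let $N_\bullet$ be the normalized complex of $H_w(P_\bullet)$. By (3), the sum of these complexes over $w$ computes the homotopy quotient of the operad $BV$ by its unary operation of degree 1. Call $w$ the weight.

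By [DCV] and [KMS], the homology of this quotient is the operad $H_*(\overline M)$. The quasi-isomorphism of [KMS] is expressed through the product and unary operations of weight $i$ and degree $2i$. So the homology of weight $w$ is $H_{2w}(\overline M)$, in simplicial degree $w$. We obtain an exact sequence
$$0\to H_{2w}(\overline M)\to N_w\to\dots\to N_1\to BV_w\to0.$$
By Lemma 6.1, $N_1,\dots,N_w$ have no Harrison cohomology. Hence
$$\mathrm{Harr}^n(H_{2w}(\overline M))\cong\mathrm{Harr}^{n-w}(BV_w).$$

Let $\mathfrak{ft}$ be the framed Drinfeld–Kohno Lie algebra. It agrees with $\mathfrak t$ in weights at least 2. Its Chevalley–Eilenberg homology is $BV$, with weight $w$ in degree $w$ [S]. This gives an exact sequence
$$0\to BV_w\to(\Lambda^w\mathfrak{ft})_w\to\dots\to(\Lambda^2\mathfrak{ft})_w\to\mathfrak t_w\to0.$$

Tamarkin's vanishing theorem [T, §6] says that a tensor product of two modules, both zero on the empty set, has no Harrison cohomology. It applies to the $w-1$ exterior powers in this sequence. Therefore $\mathrm{Harr}^{n-w}(BV_w)\cong\mathrm{Harr}^{n-2w+1}(\mathfrak t_w)$. ∎

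## 7. Appendix: proof of Lemma 5.1

Closely related formulas appear in [AT] and [Hg].### 7.1. The relative deformation complex

Let $\mathcal E$ be the integral chain operad of the positive-arity part of $E$, and let $C$ be its bar cooperad. We have $C(1)=\mathbb Z$, and each $C(n)$ is a complex of free $\mathbb Z[S_n]$-modules. The cobar construction of $C$ is a cofibrant resolution of $\mathcal E$. Put
$$D(M)=\prod_{n\ge1}\mathrm{Hom}_{S_n}(C(n),M(n)),$$
with the differential twisted by $C\to\mathcal E\to\mathbb Z[\mathrm{Com}]$. This is an exact functor of $M$.

A map of operads $E\to K(M)$ is the same as a derivation of $\mathbb Z[E]$ with values in $M$, relative to the map to $\mathbb Z[\mathrm{Com}]$. By the Dold–Kan correspondence, $\mathrm{Map}(E,K(M))$ is $\Omega^\infty$ of the part $n\ge2$ of $D(M)[1]$.

Conjugation by $K(M)(1)$ is translation by inner derivations. These are the components of the differential that leave the term $n=1$. So the homotopy quotient is $\Omega^\infty(D(M)[1])$.

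### 7.2. Comparison with the sphere

Consider contravariant functors from finite sets to the derived $\infty$-category of $\mathbb Z$, with the Day convolution. The functor $A$ represented by a point is a commutative algebra. Every complex of modules $M$ is an $A$-module, and $\mathrm{Hom}(A^{\otimes X},M)=M(X)$.

The bar–cobar resolution of $A$ as a non-unital $E_2$-algebra is freely generated by $\bigoplus_nC(n)\otimes_{S_n}A^{\otimes n}$. Hence $D(M)$ is the complex of derived $E_2$-derivations of $A$ with values in $M$. Remembering the unit of $A$ does not change this complex [L, 5.4.4.5].

The theorem of Francis [Fr] and Lurie [L, 7.3.5.1] holds for an $E_2$-algebra in any stable presentably symmetric monoidal $\infty$-category. It gives a fibre sequence
$$\mathrm{Der}_{E_2}(A,M)[-2]\to HH_{E_2}(A,M)\to\mathrm{Hom}(\mathbf 1,M).$$
The last term is $M(\emptyset)=0$. Since $A$ is commutative and $M$ is an $A$-module, the middle term is
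$$\mathrm{Hom}_{A^{\otimes S^1}}(A,M)\simeq\mathrm{Hom}_A(A^{\otimes S^2},M)=M(S^2).$$
Therefore $D(M)\simeq M(S^2)[2]$. ∎
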